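\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\MA}{\mathcal{M}}
\newcommand{\cone}{\mathcal{C}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Solvability of noncompact $L_p$-Minkowski problems]{Necessary and sufficient conditions for noncompact $L_p$-Minkowski problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterise the $L_p$ surface area measures of convex hypersurfaces asymptotic to a given pointed convex cone, in every dimension and for every $p<n+1$. We also prove uniqueness and determine exactly when the solution is complete. No regularity of the cone or of the measure is assumed, and the measure may be infinite. The proof rests on a two-sided pointwise estimate for the Monge-Amp\`ere equation by an affine invariant potential. For $p<1$ this sharpens a theorem of Huang and Liu, and for $p=1$ it answers a question of Aleksandrov studied by Schneider and by Semenov and Zhao.
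\end{abstract}

\maketitle

\section{Introduction}

Consider a convex $C^2$-hypersurface $M\subset\R^{n+1}$ with positive Gauss curvature $K$. Both $K$ and the support function $H$ are functions of the outer normal $\xi$, which ranges over the spherical image $D$ of $M$. Lutwak's $L_p$-Minkowski problem \cite{Lut} prescribes the $p$-curvature $K|H|^{p-1}=1/f$. We study its noncompact version, in which $M$ is asymptotic to a convex cone with vertex at the origin. Then $H<0$ in $D$, and
\begin{equation}\label{eqH}
\det(\nabla_{ij}H+H\delta_{ij})=f(-H)^{p-1}\quad\text{in }D,\qquad H=0\quad\text{on }\partial D.
\end{equation}
Here $D$ is open and convex and, after a rotation, $\overline D\subset\mathbb S^n_-=\{\xi_{n+1}<0\}$. If $f$ is too large near $\partial D$ there is no solution. If it is too small, the solution reaches the cone and fails to be complete.

For $p=1$, sufficient conditions were found by Pogorelov \cite{Pog} and Chou--Wang \cite{CW}. Urbas \cite{U} treated a special density arising from Gauss curvature flows. For $p<1$ and a uniformly convex domain $D$, Huang and Liu \cite[Theorems 1.1 and 3.1]{HL} obtained a complete solution when $f$ lies between $g_1(\dist(\cdot,\partial D))$ and $g_2(\dist(\cdot,\partial D))$ near $\partial D$, where
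\begin{equation}\label{HLcond}
\int_0^{r_0}g_1(t)\,dt=\infty,\qquad \int_0^{r_0}\Big(\int_s^{r_0}g_2(t)\,dt\Big)^{1/n}ds<\infty .
\end{equation}
(Our $f$ is their $\hat f^{1-p}$. Theorem 1.1 of their arXiv version also assumes $f\in L^1(D)$, which is incompatible with the lower bound; their Theorem 3.1 does not.)

For general measures and $p=1$ the problem goes back to Aleksandrov; see \cite{SZ} for its history. Schneider \cite{S18,S21} solved it for finite measures and showed that some growth restriction is necessary. Semenov and Zhao \cite{SZ} found a necessary and sufficient condition when $n=1$ and left the case $n\ge2$ open. For other exponents, existence is known for compactly supported measures and $p\neq n+1$ \cite{YYZ}, for finite measures and $0\le p\le1$ \cite{AYZ}, and for $1\le p<n+1$ when the distance to the boundary is integrable \cite{Le}. In the last setting, with $p>1$, Gu \cite{Gu} proved uniqueness among solutions of finite energy and asked whether that restriction can be removed.

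We give necessary and sufficient conditions for arbitrary $D$, arbitrary measures and all $p<n+1$. Let
\[
\cone=\{z\in\R^{n+1}:\langle z,\xi\rangle\le0\ \text{ for all }\xi\in D\}.
\]
A \emph{pseudo-cone} is a nonempty closed convex set $A\subset\cone\setminus\{0\}$ with $A+\cone=A$. It is \emph{asymptotic} if its support function $H$ tends to $0$ at $\partial D$. Let $M$ be the set of points of $\partial A$ that have an outer normal in $D$. We call $M$ \emph{complete} if $M=\partial A$. If $S_A$ denotes the surface area measure, the weak form of the equation in \eqref{eqH} is
\begin{equation}\label{eqS}
(-H)^{1-p}\,dS_A=d\sigma\quad\text{on }D,
\end{equation}
where $\sigma$ is a nonzero, locally finite Borel measure on $D$.

We work in the chart $\xi(x)=(x,-1)/\sqrt{1+|x|^2}$, in which $D$ becomes a bounded convex domain $\Omega\subset\R^n$. Put
\[
\mu(E)=\int_{\xi(E)}|\xi_{n+1}|^p\,d\sigma,\qquad d(x)=\dist(x,\partial\Omega),\qquad \ell_z(x)=-\langle z,(x,-1)\rangle,
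\]
and let $\mu^r$ be the restriction of $\mu$ to $\{d<r\}$. For $z\in\cone\setminus\{0\}$ the affine function $\ell_z$ is positive in $\Omega$. It vanishes somewhere on $\partial\Omega$ exactly when $z\in\partial\cone$.

A \emph{tree} of depth $N$ rooted at $x$ is a family of points $x_I\in\Omega$, indexed by the words $I$ of length $|I|\le N$ in the letters $0,\dots,n$, such that
\[
x_\emptyset=x,\qquad x_I=\frac{x_{I0}+\dots+x_{In}}{n+1}\quad\text{for }|I|<N.
\]
Let $S_I$ be the possibly degenerate simplex with vertices $x_{I0},\dots,x_{In}$. Write $|S_I|$ for its volume and $\frac12S_I$ for its dilate by $\frac12$ about $x_I$. We define the potential
\begin{equation}\label{defW}
W[\mu](x)=\sup\sum_{|I|<N}\frac{\big(|S_I|\,\mu(\tfrac12S_I)\big)^{1/n}}{(n+1)^{|I|}},
\end{equation}
where the supremum is over all trees of finite depth rooted at $x$.

\begin{theorem}\label{main}
Let $p<n+1$, let $D$ be any open convex set with $\overline D\subset\mathbb S^n_-$, and let $\sigma\ne0$ be a locally finite Borel measure on $D$. Fix $x_0\in\Omega$.
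\begin{itemize}
\item[(i)] Some pseudo-cone satisfies \eqref{eqS} if and only if $W[\mu](x_0)<\infty$. An asymptotic one does so if and only if
\begin{equation}\label{crit}
\lim_{r\to0}W[\mu^r](x_0)=0.
\end{equation}
The asymptotic solution $A$ is unique.
\item[(ii)] Its radial function $\rho(z)=\inf\{t>0:tz\in A\}\in(0,\infty]$ satisfies
\begin{equation}\label{radial}
C^{-1}\rho(z)^{\frac{n+1-p}{n}}\le\sup_\Omega\frac{W[\ell_z^{p-1}\mu]}{\ell_z}\le C\rho(z)^{\frac{n+1-p}{n}},\qquad z\in\cone\setminus\{0\},
\end{equation}
with $C=C(n,p)$. The hypersurface $M$ is complete if and only if the middle term is infinite for every $z\in\partial\cone\setminus\{0\}$.
\item[(iii)] If $d\sigma=f\,d\xi$ with $0<f\in C^\alpha_{\rm loc}(D)$ and $0<\alpha<1$, then $M$ is strictly convex and $H\in C^{2,\alpha}_{\rm loc}(D)\cap C(\overline D)$ solves \eqref{eqH}.
\end{itemize}
\end{theorem}

For $p=1$, part (i) answers \cite[Problem 1.1]{SZ} in all dimensions. The uniqueness statement answers Gu's question. Since $|\xi_{n+1}|$ is bounded away from zero on $D$, the class of admissible measures $\sigma$ is the same for all $p<n+1$. The hyperboloid shows that (i) fails for every $p\ge n+1$, see \S5.1. We do not treat those exponents, nor the problem with $H>0$ that is also studied in \cite{HL}.

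In the setting of Huang and Liu the conditions reduce to two integrals.

\begin{theorem}\label{unif}
Let $p<n+1$ and let $D$ be a uniformly convex $C^2$-domain. Let $d\sigma=f\,d\xi$ with $0<f\in L^1_{\rm loc}(D)$, and suppose that
\begin{equation}\label{twosided}
C^{-1}g(\dist(\xi,\partial D))\le f(\xi)\le Cg(\dist(\xi,\partial D))\quad\text{near }\partial D,
\end{equation}
where $g$ is positive and locally integrable on $(0,r_0]$. An asymptotic solution exists if and only if
\begin{itemize}
\item[(a)] $\int_0^{r_0}\big(\int_s^{r_0}g(t)\,dt\big)^{1/n}ds<\infty$,
\end{itemize}
and it is complete if and only if
\begin{itemize}
\item[(b)] $\int_0^{r_0}t^{p-1}g(t)\,dt=\infty$.
\end{itemize}
The sufficiency of \textup{(a)} needs only the upper bound in \eqref{twosided}, and that of \textup{(b)} only the lower bound.
\end{theorem}

For $g(t)=t^{-\beta}$, a complete solution therefore exists exactly when $p\le\beta<n+1$, whereas \eqref{HLcond} requires $1\le\beta<n+1$.

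For general domains and measures there is a simple test which determines the critical growth up to a Dini condition. It uses the Macbeath regions $E(x)=\{x+z:x\pm2z\in\overline\Omega\}$. Set
\[
m(x)=|E(x)|\,\mu(E(x)),\qquad \omega(t)=\sup\{m(x):d(x)\le t\}.
\]

\begin{theorem}\label{dini}
In the setting of Theorem \ref{main}, an asymptotic solution exists if $\int_0^1\omega(t)^{1/n}\,dt/t<\infty$, and only if $\omega(t)\to0$ as $t\to0$. It is complete if $m/d^{\,n+1-p}\to\infty$ at $\partial\Omega$.
\end{theorem}

Both conditions on $\omega$ are sharp when $n\ge2$. Between them, solvability depends on the position of the mass as well as on its size. In \S5.3 we give a sequence of atoms in a ball for which there is no solution, although a solution appears once each atom is moved by an arbitrarily small fraction of its Macbeath region. An exact criterion must detect this difference, which is the reason for the supremum over configurations in \eqref{defW}.

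The main step is Theorem \ref{pot}: for $p=1$ the solution is pointwise comparable to $W[\mu]$, with constants depending only on $n$. Thus $W$ plays the role that the Wolff potential has in the work of Kilpel\"ainen--Mal\'y \cite{KM} and Labutin \cite{Lab}, here up to the boundary of any convex domain. A tree is a finite martingale, and \eqref{defW} is suggested by the stochastic control formulas of Gaveau \cite{Gav} and Krylov \cite{Kry}. Those formulas involve the $n$-th root of a density and do not apply to singular measures. We reach general measures by recovering the Monge-Amp\`ere measure from second differences on simplices (Lemma \ref{key}).

Section 2 reduces the problem to an equation in $\Omega$ and constructs its minimal solution. The potential estimate is proved in \S3 and Theorem \ref{main} in \S4. Theorems \ref{unif} and \ref{dini}, together with the examples, are in \S5.

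\section{Preliminaries}

\subsection{Support function}
For a convex function $u$, let $\MA u(E)=|\partial u(E)|$ be its Monge-Amp\`ere measure. For a concave function $w$, put $\MA w=\MA(-w)$.

Extend $H$ homogeneously with degree one. The formulas
\begin{equation}\label{Aw}
w(x)=-H(x,-1)=\inf_{z\in A}\ell_z(x),\qquad A=\{z:\ell_z\ge w\text{ in }\Omega\}
\end{equation}
give a bijection between pseudo-cones and positive concave functions on $\Omega$. The set $A$ is asymptotic exactly when $w$ vanishes (that is, tends to $0$) at $\partial\Omega$. The points of $\partial A$ with normal $\xi(x)$ project onto $\partial(-w)(x)\subset\R^n$. Hence $\MA w$ is the pull-back of $|\xi_{n+1}|S_A$, see \cite[\S3]{SZ}, and \eqref{eqS} is equivalent to
\begin{equation}\label{eqw}
\MA w=w^{p-1}\mu\quad\text{in }\Omega.
\end{equation}

We use the following standard facts on concave functions \cite[Chapter 2]{Fig}.
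\begin{itemize}
\item[(M1)] If $w_j\to w$ pointwise, and hence locally uniformly, then $\MA w_j\to\MA w$ vaguely. In particular $\limsup\MA w_j(F)\le\MA w(F)$ for compact $F$.
\item[(M2)] $\MA(w_1+w_2)\ge\MA w_1+\MA w_2$.
\item[(M3)] If $G\Subset\Omega$ is open, $\MA w_1\le\MA w_2$ in $G$ and $w_1\le w_2$ on $\partial G$, then $w_1\le w_2$ in $G$.
\item[(M4)] Every finite measure on $\Omega$ equals $\MA w$ for a unique concave $w$ vanishing at $\partial\Omega$.
\end{itemize}
By concavity along chords, a nonnegative concave function is bounded and satisfies
\begin{equation}\label{harnack}
w(x)\ge\frac{d(x)}{\diam\Omega}\,\sup_\Omega w .
\end{equation}
Finally, if an affine function $\varphi$ has oscillation $a$ on a convex body $P\subset\R^n$, then
\begin{equation}\label{var}
\frac1{|P|}\int_P\varphi^2\ge4^{-n-2}a^2 .
\end{equation}
Indeed $|\varphi(y_0)|\ge a/2$ for some $y_0\in P$, and then $|\varphi|\ge a/4$ on $y_0+\frac14(P-y_0)$.

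\subsection{Minimal solutions}
From now on $p<n+1$ and
\[
\theta=\frac{n+1-p}{n}>0,\qquad\text{so that}\quad n(1-\theta)=p-1.
\]
An \emph{upper barrier} is a positive concave function $\bar w$ on $\Omega$ with $\MA\bar w\ge\bar w^{p-1}\mu$.

\begin{lemma}\label{chain}
Let $w>0$ be concave and $\ell>0$ be affine in $\Omega$. Let $\Phi\in C^2(0,\infty)$ be increasing and concave. Then $\ell\,\Phi(w/\ell)$ is concave, and
\[
\MA\big(\ell\,\Phi(w/\ell)\big)\ge\Phi'(w/\ell)^n\,\MA w .
\]
\end{lemma}

\begin{proof}
For smooth $w$, the Hessian of this function is
\[
\Phi'D^2w+\ell\,\Phi''\,D(w/\ell)\otimes D(w/\ell)\le\Phi'D^2w\le0.
\]
The general case follows by mollification and (M1).
\end{proof}

For $p>1$, the next lemma extends \cite[Theorem 1.5]{Le} to arbitrary measures.

\begin{lemma}[Comparison]\label{comp}
Let $w>0$ be concave, vanish at $\partial\Omega$, and satisfy $\MA w\le w^{p-1}\mu$. Then $w\le\bar w$ for every upper barrier $\bar w$.
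\end{lemma}

\begin{proof}
For $\varepsilon>0$ put $\bar w_\varepsilon=\bar w+\varepsilon$ if $p\le1$, and $\bar w_\varepsilon=(\bar w^\theta+\varepsilon)^{1/\theta}$ if $p>1$. This is again an upper barrier. For $p\le1$ that is clear. For $p>1$ it follows from Lemma \ref{chain}, since $\Phi(t)=(t^\theta+\varepsilon)^{1/\theta}$ is concave and $\Phi'(t)^n=(\Phi(t)/t)^{p-1}$.

As $\inf\bar w_\varepsilon>0$, the quotient $w/\bar w_\varepsilon$ attains its maximum $t$ in $\Omega$. Suppose $t>1$. Since $p-1<n$, there is $s\in(1,t)$ with $s^n\ge\max(1,t^{p-1})$. On the nonempty open set $G=\{w>s\bar w_\varepsilon\}\Subset\Omega$ we have
\[
\MA w\le\max(1,t^{p-1})\,\bar w_\varepsilon^{p-1}\mu\le\MA(s\bar w_\varepsilon).
\]
This contradicts (M3). Thus $w\le\bar w_\varepsilon$, and we let $\varepsilon\to0$.
\end{proof}

Let $\mu_j$ be the restriction of $\mu$ to $\{d\ge1/j\}$, with $j$ so large that $\mu_j\neq0$.

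\begin{lemma}\label{minimal}
For each $j$ there is a positive concave $w_j$, vanishing at $\partial\Omega$, with $\MA w_j=w_j^{p-1}\mu_j$. The $w_j$ increase to a limit $w_{p,\mu}$ that lies below every upper barrier. Either $w_{p,\mu}\equiv\infty$, or $w_{p,\mu}$ is a bounded solution of \eqref{eqw}. Any positive concave solution of \eqref{eqw} vanishing at $\partial\Omega$ equals $w_{p,\mu}$.
\end{lemma}

\begin{proof}
The existence of $w_j$ is known \cite{YYZ}; we include a short argument. By \eqref{harnack}, the positive concave functions with $w(x_0)=1$ form a compact convex set $X\subset C(\Omega)$ for locally uniform convergence. For $w\in X$, let $Tw$ be the function given by (M4) for the measure $w^{p-1}\mu_j$. If $w^{(k)}\to w$ in $X$, then $w^{(k)}/w\to1$ uniformly on the support of $\mu_j$. Hence $Tw^{(k)}/Tw\to1$ uniformly, by Lemma \ref{comp} with $p=1$. By the Schauder--Tychonoff theorem, $w\mapsto Tw/Tw(x_0)$ has a fixed point. Since $p\ne n+1$, a suitable multiple of it is the required $w_j$.

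By Lemma \ref{comp}, $w_j$ lies below $w_{j+1}$ and below every upper barrier. The dichotomy follows from \eqref{harnack} and (M1). A solution $w$ vanishing at $\partial\Omega$ is an upper barrier, so $w_{p,\mu}\le w$. Lemma \ref{comp} then gives $w\le w_{p,\mu}$.
\end{proof}

We write $v[\mu]=w_{1,\mu}$ and $v[0]=0$. By minimality and (M2), $v[\mu]$ is monotone in $\mu$, and
\begin{equation}\label{subadd}
v[t\mu]=t^{1/n}v[\mu],\qquad v[\mu+\nu]\le v[\mu]+v[\nu].
\end{equation}
By minimality and (M1), $v[\nu_k]$ increases to $v[\nu]$ whenever $\nu_k$ increases to a locally finite measure $\nu$. We also note that
\begin{equation}\label{cpt}
\sup_\Omega w_j/\varphi<\infty\quad\text{for every positive concave function }\varphi.
\end{equation}
To see this, let $t$ be the maximum of $w_j/\varphi$ on the support of $\mu_j$. The set $\{w_j>t\varphi+\varepsilon\}\Subset\Omega$ carries no mass of $\MA w_j$, so it is empty by (M3).

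\section{The case of $p=1$}

In this section, $c$ and $C$ denote positive constants depending only on $n$.

\begin{theorem}\label{pot}
For every bounded convex domain $\Omega\subset\R^n$ and every locally finite Borel measure $\mu$ on $\Omega$,
\begin{equation}\label{est}
c\,W[\mu]\le v[\mu]\le C\,W[\mu]\quad\text{in }\Omega.
\end{equation}
Moreover, $v[\mu]$ is finite and vanishes at $\partial\Omega$ if and only if \eqref{crit} holds.
\end{theorem}

For a simplex $S\subset\Omega$ with vertices $a_0,\dots,a_n$ and centre $\bar a=\frac1{n+1}\sum a_i$, put
\[
e(S)=\big(|S|\,\mu(\tfrac12S)\big)^{1/n},\qquad \Delta_Sw=w(\bar a)-\frac1{n+1}\sum_{i=0}^nw(a_i).
\]

\subsection{The lower bound}

\begin{lemma}\label{lower}
If $w\ge0$ is concave and $\MA w\ge\mu$, then $w\ge c\,W[\mu]$.
\end{lemma}

\begin{proof}
Let $S$ be nondegenerate, let $L$ be a supporting affine function of $w$ at $\bar a$, and put $\varphi=L-w\ge0$. Then $\sum\varphi(a_i)=(n+1)\Delta_Sw$, so $\varphi\le(n+1)\Delta_Sw$ on $S$ by convexity. If $x\in\frac12S$ and $z\in S-\bar a$, then $x+z/2\in S$. Hence
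\[
\partial\varphi(\tfrac12S)\subset2(n+1)(\Delta_Sw)\,(S-\bar a)^\circ,
\]
where $\circ$ denotes the polar body. By affine invariance, $|S|\,|(S-\bar a)^\circ|$ depends only on $n$. Thus $e(S)\le C\Delta_Sw$, and this is trivial for degenerate $S$. For any tree rooted at $x$,
\[
\sum_{|I|<N}\frac{\Delta_{S_I}w}{(n+1)^{|I|}}=w(x)-\sum_{|I|=N}\frac{w(x_I)}{(n+1)^N}\le w(x),
\]
which proves the lemma.
\end{proof}

\subsection{The upper bound}

\begin{lemma}\label{dpp}
If $W=W[\mu]$ is finite at one point, then it is finite and concave in $\Omega$, and $\Delta_SW\ge e(S)$ for every simplex $S\subset\Omega$.
\end{lemma}

\begin{proof}
A tree can be made deeper, without changing its sum, by repeating its last points. So any trees rooted at $a_0,\dots,a_n$ can be joined into a tree rooted at $\bar a$. This gives
\begin{equation}\label{graft}
W(\bar a)\ge e(S)+\frac1{n+1}\sum_{i=0}^nW(a_i).
\end{equation}
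Let $\Lambda$ be the set of numbers $k(n+1)^{-N}\in(0,1)$ with $k,N\in\mathbb N$. Iterate \eqref{graft} along a tree whose last generation consists of $k$ copies of $a$ and $(n+1)^N-k$ copies of $b$. We obtain
\begin{equation}\label{tconc}
W(ta+(1-t)b)\ge tW(a)+(1-t)W(b)\ge tW(a),\qquad a,b\in\Omega,\ t\in\Lambda.
\end{equation}
Given $a,x\in\Omega$, we can write $x=ta+(1-t)b$ with $b\in\Omega$ and a small $t\in\Lambda$. Hence $W$ is finite everywhere.

Now fix $a\in\Omega$ and $t\in\Lambda$. For $x$ near $a$, both $(x-ta)/(1-t)$ and $(a-tx)/(1-t)$ lie in $\Omega$, so $tW(a)\le W(x)\le W(a)/t$. As $t$ can be close to $1$, $W$ is continuous. By \eqref{tconc} it is concave.
\end{proof}

The next lemma reverses the estimate $e(S)\le C\Delta_Sw$ above. No doubling property of $\mu$ is available, so we use sets defined by symmetric second differences in place of sections. Step 1 is a form of the overlap property of Macbeath regions \cite{ELR}. Step 3 uses the logarithmic Laplace transform, whose Hessian is a covariance matrix; compare \cite{Kla}.

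\begin{lemma}\label{key}
Let $w$ be concave in $\Omega$, with $\Delta_Sw\ge e(S)$ for all simplices $S\subset\Omega$. Then $\mu\le C\MA w$.
\end{lemma}

\begin{proof}
It suffices to show that $\mu(F)\le C\MA w(F)$ for each compact subset $F$ of an open ball $B\Subset\Omega$. Extend $-w|_B$ to a Lipschitz convex function on $\R^n$, add $\varepsilon|x|^2$, and call the result $U$. Then $\Delta_S(-U)\ge e(S)$ for all $S\subset B$. For $h>0$ let
\[
Z(x)=\{z\in\R^n:U(x+z)+U(x-z)-2U(x)\le h\}.
\]
This is a symmetric convex body, contained in the ball of radius $r_h=\sqrt{h/(2\varepsilon)}$. If $L$ is a supporting affine function of $U$ at $x$, then
\begin{equation}\label{flat}
0\le U-L\le h\quad\text{on }x+Z(x).
\end{equation}
Let $F_h$ be the closed $r_h$-neighbourhood of $F$. We take $h$ so small that $x+Z(x)\subset B$ for all $x\in F_h$.

\emph{Step 1: nearby sets are comparable.} If $x'\in x+\frac12Z(x)$ and $z\in\frac12Z(x)$, then \eqref{flat} gives
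\[
U(x'+z)+U(x'-z)-2U(x')\le2h.
\]
The left side is convex in $z$ and vanishes at $z=0$, so $\frac14Z(x)\subset Z(x')$. If moreover $x'\in x+\frac18Z(x)$, it follows that $x\in x'+\frac12Z(x')$, and we may exchange the two points. Thus
\begin{equation}\label{engulf}
\tfrac14Z(x)\subset Z(x')\subset4Z(x)\quad\text{whenever }x'\in x+\tfrac18Z(x).
\end{equation}

\emph{Step 2: an upper bound for $\mu(F)$.} Let $x\in F_h$ and $\kappa=\frac12n^{-3/2}$. By John's theorem, some ellipsoid $\mathcal E$ centred at $0$ satisfies $\mathcal E\subset Z(x)\subset\sqrt n\,\mathcal E$. There is a simplex $S$ with centre $x$ such that $\frac1n\mathcal E\subset S-x\subset\mathcal E$. Then $|S|\ge c|Z(x)|$ and $\frac12S\supset x+\kappa Z(x)$. By \eqref{flat} we have $e(S)\le\Delta_S(-U)\le h$, and so
\[
\mu(x+\kappa Z(x))\le\frac{Ch^n}{|Z(x)|}.
\]
Suppose that $x'\in F$ and $x\in x'+\frac\kappa4Z(x')$. Then $x\in F_h$. By \eqref{engulf}, with the points exchanged, $x'\in x+\kappa Z(x)$ and $|Z(x')|\ge4^{-n}|Z(x)|$. Fubini's theorem gives
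\begin{equation}\label{step2}
\begin{split}
\mu(F)&=\int_F\frac1{|\frac\kappa4Z(x')|}\int_{x'+\frac\kappa4Z(x')}dx\,d\mu(x')\\
&\le C\int_{F_h}\frac{\mu(x+\kappa Z(x))}{|Z(x)|}\,dx\le C\int_{F_h}\frac{h^n}{|Z(x)|^2}\,dx .
\end{split}
\end{equation}

\emph{Step 3: the last integrand is bounded by a Hessian determinant.} The Legendre transform $U^*$ is finite and grows quadratically. Therefore
\[
U_h(x)=h\log\int_{\R^n}\exp\Big(\frac{x\cdot y-U^*(y)}h\Big)\,dy
\]
is smooth and convex. As $h\to0$, $U_h(x)$ tends to $\max_y(x\cdot y-U^*(y))=U(x)$. We claim that
\begin{equation}\label{step3}
\det D^2U_h(x)\ge\frac{c\,h^n}{|Z(x)|^2}.
\end{equation}

Fix $x$ and $y_0\in\partial U(x)$. The convex function $\psi(y)=(U(x)+U^*(y)-x\cdot y)/h$ is nonnegative and vanishes at $y_0$. Let $\pi$ be the probability measure with density proportional to $e^{-\psi}$. Differentiation gives
\[
\langle D^2U_h(x)z,z\rangle=h^{-1}\Var_\pi(y\cdot z).
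\]
Put $P=\{\psi\le1\}$. For $t\ge1$ we have $\{\psi\le t\}\subset y_0+t(P-y_0)$, so $\int e^{-\psi}\le(1+n!)|P|$. Hence the density of $\pi$ is at least $c/|P|$ on $P$.

Let $z\in\partial Z(x)$. After replacing $z$ by $-z$ if necessary, $U(x+z)-U(x)-y_0\cdot z\ge h/2$. Choose $y_+\in\partial U(x+z)$ and put $s=(y_+-y_0)\cdot z$. Then $s\ge h/2$, and
\[
h\psi(y_+)=y_+\cdot z-\big(U(x+z)-U(x)\big)\le s.
\]
By convexity of $\psi$, the point $y_1=y_0+\frac h{2s}(y_+-y_0)$ lies in $P$. Since $(y_1-y_0)\cdot z=h/2$, inequality \eqref{var} yields $\Var_\pi(y\cdot z)\ge ch^2$.

Thus $\langle D^2U_h(x)z,z\rangle\ge ch$ on $\partial Z(x)$. It follows that the ellipsoid $\{z:\langle D^2U_h(x)z,z\rangle<ch\}$ is contained in $Z(x)$. Comparing volumes gives \eqref{step3}.

\emph{Step 4: passage to the limit.} By \eqref{step2} and \eqref{step3}, $\mu(F)\le C\MA U_h(F_{h_0})$ for all small $h\le h_0$. Let $h\to0$ using (M1), and then $h_0\to0$. We get $\mu(F)\le C\MA U(F)$. Finally let $\varepsilon\to0$ and use (M1) once more.
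\end{proof}

\begin{proof}[Proof of Theorem \ref{pot}]
We may assume $\mu\neq0$. The first inequality in \eqref{est} follows from Lemma \ref{lower}. If $W[\mu]\not\equiv\infty$, then $CW[\mu]$ is an upper barrier for $p=1$ by Lemmas \ref{dpp} and \ref{key}. This gives the second inequality.

By \eqref{est} and \eqref{harnack}, condition \eqref{crit} says that $\sup_\Omega v[\mu^r]\to0$. Suppose that this holds. We have $v[\mu]\le v[\mu-\mu^r]+v[\mu^r]$, and the first term vanishes at $\partial\Omega$ because its measure has compact support. Hence $v[\mu]$ is finite and vanishes at $\partial\Omega$.

Conversely, suppose that $v[\mu]<\varepsilon$ on $\{d<r\}$. Then $\min(v[\mu],\varepsilon)$ is an upper barrier for $\mu^r$, so $v[\mu^r]\le\varepsilon$.
\end{proof}

\section{The case of $p<n+1$}

We compare general exponents with $p=1$ by taking powers. This device is used for barriers in \cite[\S3.1]{HL}, and by Brezis and Kamin \cite{BK} for sublinear equations. Inserting an affine weight lets it detect completeness as well.

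\begin{lemma}\label{reduce}
Let $\ell$ be affine and positive in $\Omega$. Put $w=w_{p,\mu}$, $v=v[\ell^{p-1}\mu]$, $a=\sup w/\ell$ and $b=\sup v/\ell$. Then, with infinite values allowed,
\begin{equation}\label{ab}
\min(1,\theta)\,b\le a^\theta\le\max(1,\theta)\,b .
\end{equation}
If $a<\infty$, then
\begin{align}
\theta^{-1}(w/\ell)^\theta&\le v/\ell\le a^{\theta-1}\,w/\ell&&\text{for }p\le1,\label{ple}\\
\theta^{-1}(w/\ell)^\theta&\ge v/\ell\ge a^{\theta-1}\,w/\ell&&\text{for }p\ge1.\label{pge}
\end{align}
\end{lemma}

\begin{proof}
Each of $w,v,a,b$ is the increasing limit of the same quantity for $\mu_j$. So we may assume that $\mu$ has compact support. Then $a,b<\infty$ by \eqref{cpt}.

Let $p\le1$, so that $\theta\ge1$. The function $\Phi(t)=(\theta t)^{1/\theta}$ is concave and satisfies $(\Phi')^n=\Phi^{p-1}$. By Lemma \ref{chain}, $\ell\,\Phi(v/\ell)$ is an upper barrier, which gives the first inequality in \eqref{ple}. Since $w\le a\ell$, we have $\MA w\ge a^{p-1}\ell^{p-1}\mu$, which gives the second.

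Let $p\ge1$, so that $\theta\le1$. By Lemma \ref{chain}, $\MA\big(\theta^{-1}\ell\,(w/\ell)^\theta\big)\ge\ell^{p-1}\mu$, which gives the first inequality in \eqref{pge}. The second follows from $\MA w\le a^{p-1}\ell^{p-1}\mu$ and Lemma \ref{comp} with $p=1$.

Taking suprema in \eqref{ple} and \eqref{pge} proves \eqref{ab}.
\end{proof}

\subsection{Existence}
By Lemma \ref{minimal}, a pseudo-cone satisfying \eqref{eqS} exists if and only if $w_{p,\mu}$ is finite. An asymptotic one exists if and only if, in addition, $w_{p,\mu}$ vanishes at $\partial\Omega$, and it is then unique. Lemma \ref{reduce} with $\ell=1$ shows that $w_{p,\mu}$ has either property exactly when $v[\mu]$ does. Theorem \ref{main}(i) now follows from Theorem \ref{pot}.

\subsection{Completeness}
Let $A$ be the asymptotic solution and $w=w_{p,\mu}$. By \eqref{Aw}, $\rho(z)=\sup_\Omega w/\ell_z$. So \eqref{radial} follows from \eqref{ab} and \eqref{est}. The rest of Theorem \ref{main}(ii) is contained in the next lemma.

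\begin{lemma}\label{complete}
$M$ is complete if and only if $\rho=\infty$ on $\partial\cone\setminus\{0\}$. This holds if $w/d\to\infty$ at $\partial\Omega$, and fails if $w/d$ is bounded.
\end{lemma}

\begin{proof}
The condition on $\rho$ means that $A\cap\partial\cone=\emptyset$. A point $z\in\partial A\setminus M$ has an outer normal $\xi\in\partial D$. Then $\langle z,\xi\rangle=H(\xi)=0$, so $z\in\partial\cone$. Conversely, if $z\in A\cap\partial\cone$, then $2z\in\partial A$ and $\ell_{2z}>w$ in $\Omega$, so $2z\notin M$. This proves the equivalence.

Suppose that $z\in A\cap\partial\cone$, so that $\ell_z\ge w$ and $\ell_z(\bar x)=0$ for some $\bar x\in\partial\Omega$. On the segment from $x_0$ to $\bar x$ we have $w\le\ell_z\le Cd$. Hence $w/d$ does not tend to infinity. On the other hand, if $w\le Cd$, then $w\le C\ell$, where $\ell$ is the distance to a supporting hyperplane of $\Omega$. In that case $A$ meets $\partial\cone$.
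\end{proof}

\subsection{Regularity}
Under the hypothesis of (iii), the convex function $u=-w$ solves
\[
\det D^2u=(1+|x|^2)^{-\frac{n+p+1}2}f(\xi(x))\,(-u)^{p-1}
\]
in the Aleksandrov sense. The right side is positive and locally $C^\alpha$. For $n=1$ the assertion is immediate, so let $n\ge2$.

Consider the set in $\overline\Omega$ where $u$ agrees with a supporting affine function at an interior point. By Caffarelli's localisation theorem \cite{C1}, this set is a single point or has no extreme point in $\Omega$. In the second case $u$ vanishes at all its extreme points, and hence on the whole set. This contradicts $u<0$ in $\Omega$. So $u$ is strictly convex.

A strictly convex solution with a positive $C^\alpha$ right side is locally $C^{2,\alpha}$ \cite{C2}. Hence $M$, which is the graph of the Legendre transform of $u$ over the open set $Du(\Omega)$, is a strictly convex $C^{2,\alpha}$-hypersurface. The proof of Theorem \ref{main} is finished. \qed

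\section{Explicit conditions}

In this section, constants may depend on the data unless we indicate otherwise.

\subsection{Uniformly convex domains}
Let $D$ be as in Theorem \ref{unif}, so that $\Omega$ is a uniformly convex $C^2$-domain. Near $\partial\Omega$, the function $\varrho(x)=\dist(\xi(x),\partial D)$ is $C^2$ with nonzero gradient, and $D^2\varrho$ is negative definite on $(D\varrho)^\perp$. For large $\lambda$, the function $\delta=(1-e^{-\lambda\varrho})/\lambda$ therefore satisfies
\[
cI\le-D^2\delta\le CI,\qquad c\le|D\delta|\le C
\]
near $\partial\Omega$. Conditions (a) and (b) are unchanged by this change of variable and by decreasing $r_0$. So we may read \eqref{twosided} as a comparison of the density of $\mu$ with $g(\delta)$.

For small $r$, let $\delta_r=\min(\delta,r)$, extended by $r$ to the rest of $\Omega$. This function is concave and comparable to $d$. For a positive function $q$ on $(0,r)$, integrable away from $0$, put
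\[
v_q=v\big[q(\delta)\mathbf 1_{\{\delta_r<r\}}\,dx\big],\qquad \Phi_q(t)=\int_0^t\Big(\int_s^rq\Big)^{1/n}ds .
\]
The function $\Phi_q(\delta)$ is the barrier of Chou and Wang \cite{CW}. We show that it is also a lower bound.

\begin{lemma}\label{collar}
If $r$ is small, then $c\,\Phi_q(\delta_r)\le v_q\le C\,\Phi_q(\delta_r)$, with constants independent of $q$.
\end{lemma}

\begin{proof}
By monotone convergence we may assume that $q$ is bounded. Let $Q(s)=\int_s^rq$ and $B=\Phi_q(\delta_r)$. Then $B$ is concave, is $C^1$, and vanishes at $\partial\Omega$. On $\{\delta_r=r\}$ its gradient is zero, so $\MA B$ has no mass there. Elsewhere $B$ is locally $C^{1,1}$, and almost everywhere
\[
\det(-D^2B)=\det(-D^2\delta)\Big(Q(\delta)+\frac{q(\delta)}n\big\langle(-D^2\delta)^{-1}D\delta,D\delta\big\rangle\Big).
\]
This is comparable to $(Q+q)(\delta)$, uniformly in $r$. By Lemma \ref{comp} and \eqref{subadd},
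\[
v_q\le CB,\qquad B\le C(v_q+v_Q).
\]
Apply the first inequality to $Q$ in place of $q$. Since $\int_s^rQ\le rQ(s)$, it gives $v_Q\le Cr^{1/n}B$. For small $r$, this term can be absorbed in the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unif}]
Fix a small $r$, and let $\nu$ be the restriction of $\mu$ to the compact set $\{\delta_r=r\}$. If (a) holds, then $v[\mu]\le v[\nu]+C\Phi_g(\delta_r)$, which vanishes at $\partial\Omega$. If (a) fails, then $v[\mu]\ge cv_g\equiv\infty$. By \S4.1 this settles existence.

Now let $w$ be the solution, and put $q(t)=t^{p-1}g(t)$. Suppose that (b) fails, and let $B=v[\delta_r^{p-1}\mu]$. By Lemma \ref{collar}, \eqref{subadd} and \eqref{cpt}, we have $B\le Cd$. By \eqref{harnack}, $B\ge cd$. Hence $\MA B\ge cB^{p-1}\mu$, and a large multiple of $B$ is an upper barrier. So $w\le Cd$, and $M$ is not complete by Lemma \ref{complete}.

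Suppose that (b) holds. Put $q_k=\min(q,k)$, $V_k=v_{q_k}$ and $T_k=(\int_0^rq_k)^{1/n}$, so that $T_k\to\infty$. By Lemma \ref{collar},
\[
V_k\le CT_k\delta_r,\qquad \liminf_{x\to\partial\Omega}V_k/d\ge cT_k,
\]
with constants independent of $k$. If $p\ge1$, then $w\ge c\delta_r$ gives $\MA w\ge c\MA V_k$, and so $w\ge cV_k$. If $p<1$, then
\[
\MA V_k\le C\delta_r^{p-1}\mu\le CT_k^{1-p}V_k^{p-1}\mu,
\]
and Lemma \ref{comp} gives $w\ge c\,T_k^{-(1-p)/(n+1-p)}V_k$. In both cases
\[
\liminf_{x\to\partial\Omega}w/d\ge c\,T_k^{\min(1,1/\theta)}.
\]
Let $k\to\infty$ and apply Lemma \ref{complete}.
\end{proof}

We can now see that the range $p<n+1$ in Theorem \ref{main} is optimal. On the unit ball, $w=(1-|x|^2)^{1/2}$ describes the hyperboloid, which is complete and asymptotic to its cone. It solves \eqref{eqw} with $d\mu=(1-|x|^2)^{-(n+1+p)/2}dx$. For $p\ge n+1$ this density is at least $cd^{-n-1}$. So $W[\mu]\equiv\infty$ by Lemma \ref{collar} and Theorem \ref{pot}.

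\subsection{General convex domains}
Here the distance is replaced by
\[
b(x)=|(\Omega-x)^\circ|^{-1/(n+1)}.
\]
Up to a constant factor, this is a power of Vinberg's characteristic function \cite{Vin} of the cone over $\Omega$.

\begin{lemma}\label{vinberg}
The function $b$ is concave and vanishes at $\partial\Omega$. For each $x\in\Omega$ there is $\bar y\in\R^n$ such that
\[
b(x+z)\le b(x)(1-\bar y\cdot z-c_n)\quad\text{whenever }x+z\in\partial E(x),
\]
where $c_n>0$ depends only on $n$.
\end{lemma}

\begin{proof}
The body $P=(\Omega-x)^\circ$ contains the ball of radius $1/\diam\Omega$ about $0$ and a point of norm $1/d(x)$. Hence $b^{n+1}\le Cd$.

Let $\mathbb E$ denote the average over $y\in P$. Put $\bar y=\mathbb Ey$ and $X=1-y\cdot z$, where $x+z\in\Omega$. The map $y\mapsto y/X$ takes $P$ onto $(\Omega-x-z)^\circ$ and has Jacobian $X^{-n-1}$. By the inequality between power means,
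\[
\frac{b(x+z)}{b(x)}=(\mathbb EX^{-n-1})^{-\frac1{n+1}}\le(\mathbb E\sqrt X)^2=1-\bar y\cdot z-\Var\sqrt X .
\]
In particular $b$ is concave. If $x+z\in\partial E(x)$, then $\max_P|y\cdot z|=\frac12$. So $X$ takes values in $[\frac12,\frac32]$ and has oscillation at least $\frac12$. Therefore $\Var\sqrt X\ge\frac16\Var X\ge c_n$ by \eqref{var}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dini}]
Write $E=E(x)$. By John's theorem, $|E|\,|(E-x)^\circ|$ lies between two positive constants depending only on $n$.

Let $w$ be an asymptotic solution. By concavity, $\frac12w(x)\le w\le2w(x)$ on $E$. A supporting affine function of $w$ at $x'\in E$ is nonnegative on $x'+(E-x)\subset\overline\Omega$, so its slope lies in $2w(x)(E-x)^\circ$. Thus
\[
c\,w(x)^{p-1}\mu(E)\le\MA w(E)\le\frac{Cw(x)^n}{|E|},
\]
that is, $m\le Cw^{n+1-p}$. This proves that $\omega(t)\to0$. With Lemma \ref{complete}, it also proves the assertion on completeness.

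Conversely, assume the Dini condition. Since $m$ is locally bounded, $\omega$ is bounded. For $0<s\le\max b$, define the nonincreasing function
\[
\phi(s)=1+\sup\{m(x)^{1/n}/b(x):b(x)\ge s\}.
\]
By \eqref{harnack} we have $d\le Cb$. As $\omega$ is nondecreasing, it follows that
\[
\phi(s)\le1+\int_s^\infty\omega(Ct)^{1/n}\,\frac{dt}{t^2}.
\]
So $\phi$ is integrable, and $\Phi(t)=\int_0^t\phi$ is increasing and concave.

We claim that $v[\mu_j]\le\lambda\Phi(b)$ for all $j$, if $\lambda=\lambda(n)$ is large. Otherwise $v[\mu_j]-\lambda\Phi(b)$ attains a positive maximum at some $x\in\Omega$. Put $\tau=\phi(b(x))\,b(x)>m(x)^{1/n}$. By Lemma \ref{vinberg} and the concavity of $\Phi$,
\[
v[\mu_j](x+z)\le v[\mu_j](x)-\lambda\tau\,\bar y\cdot z-c_n\lambda\tau\quad\text{for }x+z\in\partial E.
\]
Hence the slopes of the supporting functions of $v[\mu_j]$ at points of $E$ cover a translate of the interior of $c_n\lambda\tau(E-x)^\circ$. This gives $(\lambda\tau)^n\le C(n)\,m(x)$, which is false for large $\lambda$.

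The claim shows that $v[\mu]\le\lambda\Phi(b)$, and the right side vanishes at $\partial\Omega$. By \S4.1 an asymptotic solution exists.
\end{proof}

\subsection{Sharpness}
Let $\eta$ be positive, bounded and nondecreasing, with $\int_0^1\eta(t)^{1/n}dt/t=\infty$. On the unit ball, let $\mu$ have density $g(d)$, where $g(t)=c\,t^{-n-1}\eta(t/2)$. We have $|E(x)|\le Cd(x)^{(n+1)/2}$, and $\frac12d(x)\le d\le2d(x)$ on $E(x)$. So $\omega\le\eta$ if $c$ is small. But $(\int_s^{2s}g)^{1/n}\ge c'\eta(s/2)^{1/n}/s$, and there is no solution by Theorem \ref{unif}. Thus the Dini condition cannot be weakened.

The last result shows that $\omega$ may nevertheless tend to zero arbitrarily slowly for a solvable measure. With $a_k=1/k$, it gives the instability described in \S1.

\begin{theorem}\label{example}
Let $n\ge2$ and $p<n+1$, and let $\Omega$ be the unit ball centred at $e_n$. For $0\le\varepsilon\le1$ and positive numbers $a_k\to0$, let $\mu_\varepsilon$ consist of atoms of mass $a_k2^{(n+1)k}$ at the points
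\[
P_k=\varepsilon2^{-k}e_1+4^{-k}e_n,\qquad k\ge1.
\]
If $\varepsilon>0$, there is an asymptotic solution for $\mu_\varepsilon$. If $\varepsilon=0$ and $\sum a_k=\infty$, no pseudo-cone is a solution.
\end{theorem}

\begin{proof}
By \S4.1 we may take $p=1$. Write $x=(x',x_n)$, so that $\Omega=\{|x'|^2<2x_n-x_n^2\}$.

Let $\varepsilon>0$. The function $U=(|x'|^2/x_n)^2$ is convex in $\{x_n>0\}$ and at most $4$ in $\Omega$. It is invariant under the maps $T_kx=(2^kx',4^kx_n)$, and its Hessian is positive definite at $P_0=\varepsilon e_1+e_n$. Let $L$ be its tangent affine function at $P_0$. By convexity there is $\gamma\in(0,1)$ such that
\[
U(x)-L(x)\ge\gamma|x-P_0|\quad\text{if }x_n>0\text{ and }|x-P_0|\ge\tfrac12 .
\]
Define the convex function
\[
V(x)=\sup\{L(T_kx)+y\cdot(T_kx-P_0):k\ge1,\ |y|\le\gamma\}.
\]
Then $V\le U+1\le5$ in $\Omega$. We have $T_kP_k=P_0$, and $|T_kP_j-P_0|\ge\frac34$ for $j\ne k$. Hence $V(P_k)=U(P_k)$, and every affine function with index $k$ in the supremum supports $V$ at $P_k$. It follows that
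\[
|\partial V(P_k)|\ge c\det T_k=c\,2^{(n+1)k}.
\]
Using multiples of the bounded function $6-V$ as upper barriers, we get
\[
v[\mu_\varepsilon^r]\le C\sup\{a_k^{1/n}:d(P_k)<r\}\to0\quad\text{as }r\to0.
\]
So \eqref{crit} holds.

Let $\varepsilon=0$, and suppose that $w$ is positive and concave with $\MA w=\mu_0$. Then $w$ is bounded. The horizontal disc of radius $2^{-k}$ about $P_k$ lies in $\Omega$, so every supporting slope $y$ of $w$ at $P_k$ satisfies $|y'|\le C2^k$. These slopes form a convex set of volume $a_k2^{(n+1)k}$. Their last coordinates therefore fill an interval of length at least $ca_k4^k$.

Thus the derivative of $\varphi(t)=w(te_n)$ drops by at least $ca_k4^k$ at $t=4^{-k}$. The function $\varphi(t)-t\varphi'(t)$ is nonnegative and nondecreasing on $(0,1]$, and it jumps by at least $ca_k$ at $4^{-k}$. Hence $\sum a_k<\infty$.
\end{proof}

\end{document}
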